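\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}{\operatorname*{av}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Analyticity of correlation functions]{Analyticity of the correlation
functions of Coulomb and Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At every positive temperature, the microscopic correlation functions of Coulomb
and Riesz gases in an analytic potential are real analytic away from the
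diagonals, uniformly in the number of particles, and every limiting density is an
entire function. This applies to the $\Sine$ process for all $\beta>0$, and shows
that bulk universality for $\beta$-ensembles holds pointwise whenever it holds
weakly.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A gas of $N$ classical particles with positions
$X=(x_1,\dots,x_N)\in\R^{dN}$ is described by the energy
\begin{equation}\label{H}
H(X)=\sum_{i<j}g(x_i-x_j)+\sum_{j=1}^N U(x_j),\qquad
g(x)=\begin{cases}|x|^{-s},& s>0,\\ -\log|x|,& s=0.\end{cases}
\end{equation}
Here $U:\R^d\to\R\cup\{+\infty\}$ is a measurable external potential, and
$\max(d-2,0)\le s<d$. We set
\[
\alpha=d-s\in(0,2],\qquad p=d+\alpha .
\]
The case $\alpha=2$ is the Coulomb gas in dimension $d\ge2$. The case $d=1$,
$s=0$ is the $\beta$-ensemble of random matrix theory. The remaining cases are
Riesz gases. See \cite{Fo,Le} for background.

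At inverse temperature $\beta>0$ the particles have the law
$Z^{-1}e^{-\beta H}dX$. We assume that $Z<\infty$ and, if $s>0$, that
$e^{-\beta U}$ is integrable. The local structure of the gas is recorded by the
{\bf correlation functions}
\begin{equation}\label{rho}
\rho_k(x_1,\dots,x_k)=\frac{N!}{(N-k)!}\,\frac1Z\int e^{-\beta H(X)}\,
dx_{k+1}\cdots dx_N ,
\end{equation}
of which $\rho_1$ is the density.

Lengths in \eqref{H} are measured in units of the interparticle distance. A gas
confined by a fixed potential $V$ and viewed from a point $\xi_0$ corresponds to
\begin{equation}\label{scaling}
U(x)=N^{\alpha/d}\,V(\xi_0+N^{-1/d}x).
\end{equation}
Our only further assumption is local. For two numbers $L,M\ge1$ we require:
\begin{itemize}
\item[{\bf (A)}] $N\le ML^d$, and $U$ extends from the real ball $\{|x|<2L\}$ to a
holomorphic function on $\{z\in\C^d:|z|<2L\}$ with
$\|\nabla^2U\|\le ML^{\alpha-2}$.
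\end{itemize}
If $V$ is real analytic near $\xi_0$, then \eqref{scaling} satisfies (A) for
large $N$, with $M$ fixed and $L$ proportional to $N^{1/d}$. The point $\xi_0$ may
lie in the bulk of the gas, on its boundary, or outside.

The functions $\rho_k$ are well understood at the temperatures for which they can
be computed. These are $\beta=1$ and even $\beta$ on the line, and $\beta=2$ in
the plane \cite{Fo}. In the last case Ameur, Kang and Makarov \cite{AKM} used the
determinantal structure to show that subsequential limits of the density are real
analytic, and that they are either positive everywhere or zero.

Much less is known at other temperatures. Local laws were proved by Armstrong and
Serfaty \cite{AS} for Coulomb gases and by Peilen and Serfaty \cite{PS} for Riesz
gases. Thoma \cite{Th} obtained upper bounds on all $\rho_k$ in the Coulomb case,
uniformly in $N$. The strongest regularity result in $d\ge2$ that we know of is due
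to Ameur and Troedsson \cite{AT}. For a class of planar potentials, and for
$\beta\ge1$ in our normalisation, they show that the densities are equicontinuous
and have Lipschitz subsequential limits. On the line, the bulk limit of the Gaussian
ensemble is the $\Sine$ process of Valk\'o and Vir\'ag \cite{VV}. Its correlation
functions have recently been expressed as expectations by Qu and Valk\'o
\cite{QV} (for $k=2$) and by Assiotis and Najnudel \cite{AN}. Universality of this
limit is known in the sense that $\rho_k$ converges after integration against test
functions \cite{BEY,LSY}.

This leaves two questions which, to our knowledge, are open for general $\beta$:
\begin{itemize}
\item[i)] How regular are the limiting correlation functions, and can they have
zeros off the diagonals?
\item[ii)] Does weak convergence of the correlation functions imply pointwise
convergence?
\end{itemize}
There are two obstacles. The integrand in \eqref{rho} is in general not analytic,
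since the integration variables pass through $x_1,\dots,x_k$. Moreover $g$ has
long range, so that each derivative produces sums over all particles which do not
converge absolutely as $N\to\infty$. We answer both questions for all the gases
above. For $\eta>0$ let
\[
\Omega_k=\big\{x+iy\in\C^{dk}\,\big|\,|y_a-y_b|<\eta|x_a-x_b|
\text{ for all }a\ne b\big\}.
\]
The real points of $\Omega_k$ are the $k$-tuples of distinct points, and
$\Omega_1=\C^d$.

\begin{thm}\label{thm:main}
Let $\beta>0$ and $1\le k\le N$, and assume {\rm(A)}. There exist
$\eta=\eta(d,s,k)>0$, $m=m(d,s)\in\mathbb N$ and $C=C(d,s,k,\beta,M)$ with the
following properties.
\begin{itemize}
\item[{\bf i)}] $\rho_k$ has a holomorphic extension to
$\{z\in\Omega_k:1+|z|<L/C\}$, and there
\[
|\rho_k(z)|\le e^{C(1+|z|)^p}.
\]
\item[{\bf ii)}] For real $x$ with $1+|x|<L/C$,
\[
\rho_k(x)\le e^{C(1+|x|)^p}\prod_{a<b}e^{-\beta g(x_a-x_b)} .
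\]
\item[{\bf iii)}] For real $x,h$ with $x+ih\in\Omega_k$ and $1+|x+ih|<L/C$,
\[
\rho_k(x+h)\ge e^{-C(1+|x+ih|)^p}\rho_k(x)^m .
\]
\end{itemize}
\end{thm}

For Coulomb gases, bounds of the form ii) are due to Thoma \cite{Th}. Since no
constant depends on $N$, the theorem carries over to the thermodynamic limit.

\begin{cor}\label{cor:limit}
Consider a sequence of gases satisfying {\rm(A)}, with $d,s,\beta,M$ fixed and
$N,L\to\infty$. The point processes $\sum_j\delta_{x_j}$ are tight. Suppose they
converge in law along a subsequence. Then the limit has correlation functions
$\rho_k^\infty$ of all orders, and along this subsequence:
\begin{itemize}
\item[{\bf i)}] $\rho_k\to\rho_k^\infty$ locally uniformly on $\R^{dk}$ and on
$\Omega_k$. Thus $\rho_k^\infty$ is real analytic away from the diagonals, and all
derivatives converge there.
\item[{\bf ii)}] $\rho_1^\infty$ is an entire function on $\C^d$ of order at most
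$p$.
\item[{\bf iii)}] Each $\rho_k^\infty$ either vanishes identically or is strictly
positive at every $k$-tuple of distinct real points.
\end{itemize}
\end{cor}

\begin{cor}\label{cor:sine}
For every $\beta>0$, all correlation functions of the $\Sine$ process are real
analytic and strictly positive away from the diagonals. Let $d=1$, $s=0$, and let
$V$ in \eqref{scaling} be real analytic near $\xi_0$. If $\rho_k$ converges in the
sense of distributions to the $k$-point function of a dilate of $\Sine$, then it
converges locally uniformly on $\R^k$.
\end{cor}

The hypothesis in the last statement is bulk universality at fixed energy. It holds
for the Gaussian ensemble and all $\beta>0$ by \cite{VV} and
Corollary~\ref{cor:limit}. For general potentials and $\beta\ge1$, see \cite{LSY}.

\begin{remark}[The diagonals]
The diagonals have to be excluded. If $s>0$, then by Theorem~\ref{thm:main}~ii)
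the function $\rho_2^\infty$ vanishes to infinite order at $x_1=x_2$. It is
therefore not analytic there, unless it is identically zero.
\end{remark}

\begin{remark}[Lower bounds]
For $k=1$ the condition $x+ih\in\Omega_1$ is void. Hence, for fixed $R$ and large
$L$,
\[
\inf_{|x|<R}\rho_1(x)\ge C_R^{-1}\Big(\int_{|x|<R}\rho_1\Big)^m ,
\]
with $C_R$ independent of $N$. A lower bound on the expected number of particles in
one fixed ball, such as local laws provide in the bulk \cite{AS}, is thus turned
into a pointwise one.
\end{remark}

\begin{remark}[Crystals]
We do not prove that the limit in Corollary~\ref{cor:limit} is unique, and the
result does not exclude phase transitions. If $\rho_1^\infty$ is periodic, a shift
of the contour shows that its Fourier coefficient at the wave vector $K$ is
$O(\exp(-b|K|^{p/(p-1)}))$ for some $b>0$. We do not claim that the exponent $p$
is optimal.
\end{remark}

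{\it Organisation of the paper:}\\
Section~\ref{sec:basic} contains two elementary facts. In
Section~\ref{sec:moments} we state an exponential moment bound for the local energy
and the particle numbers, Lemma~\ref{lem:moment}. It is proved in
Appendix~\ref{app} by Thoma's method of isotropic averaging \cite{Th}, which we
extend to Riesz kernels and to the line.

Section~\ref{sec:deform} contains the proof of Theorem~\ref{thm:main}. We displace
$x_1,\dots,x_k$ into the complex domain and let the particles near them follow, so
that the singularities of $g$ are not crossed. Moving colliding particles together
is the technique by which Fournais, M.~and T.~Hoffmann-Ostenhof and \O stergaard
S\o rensen \cite{FHHS} proved analyticity of electronic densities. We implement it
with the distortions of Hunziker \cite{Hu}, as Jecko \cite{Je} did for that problem.
Complex shifts of Gibbs integrals also go back to McBryan and Spencer \cite{MS}. For
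Coulomb gases the change in energy is not absolutely summable, even at second order.
There we use that $g$ is harmonic to dominate one imaginary deformation by finitely
many real ones (Lemma~\ref{lem:energy}). The corollaries are proved in
Section~\ref{sec:limit}.

\section{Basic facts and notation}\label{sec:basic}

Constants denoted by $c,c_0,c_1,\dots$ depend only on $d$ and $s$. Constants denoted
by $C,C_1$ may also depend on $k,\beta,M$. None depends on $N$ or $L$. We write
$B_r$ for the open ball of radius $r$ about $0$ in $\R^d$, $x_{ij}=x_i-x_j$, and
$\av_{R\in\Gamma}$ for the arithmetic mean over a finite set $\Gamma$.

For $x\in\R^d\setminus\{0\}$ and $w\in\C^d$ with $|w|\le|x|/4$, we define $g(x+w)$
by replacing $|x|^2$ with $(x+w)\cdot(x+w)$ and taking principal branches. This is
holomorphic in $w$. By scaling and Cauchy's estimates, for $|w|\le|x|/8$ and
$q\in\{2,4\}$,
\begin{equation}\label{taylor}
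\Big|g(x+w)-\sum_{n<q}\frac1{n!}(w\cdot\nabla)^ng(x)\Big|
\le c\,|w|^q|x|^{-s-q}.
\end{equation}
From now on we take
\[
q=2\ \text{ if }\alpha<2,\qquad q=4\ \text{ if }\alpha=2 .
\]
What matters is that $s+q>d$ in both cases.

\begin{prop}\label{prop:means}
There are finite sets $\Gamma_0,\Gamma_1$ of real $d\times d$ matrices, with
$\Gamma_0=-\Gamma_0$ and $1\in\Gamma_1=-\Gamma_1$, and a number
$\varepsilon_0=\varepsilon_0(d,s)>0$, such that for real $x\neq0$ and real $w$ with
$|w|\le\varepsilon_0|x|$,
\[
\Big|\re g(x+iw)-\av_{R\in\Gamma_0}g(x+Rw)\Big|
+\Big|g(x)-\av_{R\in\Gamma_1}g(x+Rw)\Big|\le c\,|w|^q|x|^{-s-q}.
\]
\end{prop}

\begin{proof}
We use \eqref{taylor}. Terms of odd order drop out of the means by symmetry, and
they are purely imaginary in $g(x+iw)$. If $\alpha<2$, we can therefore take
$\Gamma_0=\{0\}$ and $\Gamma_1=\{\pm1\}$.

If $\alpha=2$, let $\Gamma_1$ be the group of signed permutation matrices, and put
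$D(w)=(w\cdot\nabla)^2g(x)$. Then
\[
\av_{R\in\Gamma_1}D(Rw)=d^{-1}|w|^2\Delta g(x)=0 ,
\]
which gives the bound for $\Gamma_1$. It also gives
$\sum_{R\in\Gamma_1\setminus\{\pm1\}}D(Rw)=-2D(w)$. Take
\[
\Gamma_0=\lambda\,(\Gamma_1\setminus\{\pm1\}),\qquad
\lambda^2=(|\Gamma_1|-2)/2 .
\]
Then $\av_{R\in\Gamma_0}D(Rw)=-D(w)=D(iw)$, so the terms of second order agree.
\end{proof}

We put $m=|\Gamma_1|$. We decrease $\varepsilon_0$ so that
$\varepsilon_0\|R\|\le1/8$ for all $R\in\Gamma_0\cup\Gamma_1$. If $s>0$, we also
arrange that $\re g(x+w)\ge0$ for all complex $w$ with $|w|\le\varepsilon_0|x|$.

Next we interpolate displacements of $k$ points by a vector field. For distinct
$x_1,\dots,x_k\in B_{r/4}$ and $h\in\C^{dk}$, define the norm
\[
\|h\|_{x,r}=\max\Big\{\max_a\frac{|h_a|}{r},\
\max_{a\ne b}\frac{|h_a-h_b|}{|x_a-x_b|}\Big\}.
\]

\begin{prop}\label{prop:interp}
There is a linear map $h\mapsto\Theta_h\in C_c^\infty(B_{r/2};\C^d)$ such that
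$\Theta_h$ is real for real $h$,
\[
\Theta_h(x_a)=h_a\quad(1\le a\le k),\qquad \Lip\Theta_h\le9^k\|h\|_{x,r}.
\]
\end{prop}

\begin{proof}
Choose a real $\chi\in C_c^\infty(B_1)$ with $\chi(0)=1$ and $\Lip\chi\le2$. Let
$d_1=r/4$ and $d_a=\min\{r/4,\min_{b<a}|x_a-x_b|\}$. Starting from $\Theta^0=0$, set
\[
\Theta^a=\Theta^{a-1}+\big(h_a-\Theta^{a-1}(x_a)\big)\,
\chi\big((\,\cdot-x_a)/d_a\big).
\]
Then $\Theta^a(x_b)=h_b$ for $b\le a$, and $\Lip\Theta^1\le8\|h\|_{x,r}$. For
$a\ge2$ there is $b<a$ with $|x_a-x_b|\le2d_a$. Hence
\[
|h_a-\Theta^{a-1}(x_a)|\le2d_a\big(\|h\|_{x,r}+\Lip\Theta^{a-1}\big),
\]
and so $\Lip\Theta^a\le5\Lip\Theta^{a-1}+4\|h\|_{x,r}$. Take $\Theta_h=\Theta^k$.
\end{proof}

\section{Exponential moments of the local energy}\label{sec:moments}

Given distinct points $x=(x_1,\dots,x_k)$, let
\[
d\mu_x=\frac{N!}{(N-k)!}\,Z^{-1}e^{-\beta H(X)}\,dx_{k+1}\cdots dx_N ,
\qquad G(x)=\sum_{a<b\le k}g(x_{ab}).
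\]
The total mass of $\mu_x$ is $\rho_k(x)$. Let $n_r=n_r(X)$ be the number of
particles in $B_r$, the first $k$ included. For a fixed $r\ge1$ we write
\[
r_l=2^lr,\qquad u_l=n_{r_l}/r_l^d\qquad(l\ge0).
\]
Fix $\delta=\frac12\min(\alpha,q-\alpha)$ and define
\[
P_r=\sum_{\substack{i<j,\ j>k\\ x_i,x_j\in B_r}}|x_{ij}|^{-s},
\qquad
T_r=r^p\sum_{l\ge0}2^{-\delta l}u_l^2 .
\]
For $s=0$ the first sum simply counts pairs.

\begin{lemma}\label{lem:moment}
There exist $c_0,c_1\in(0,1)$ and $C$ such that, for $1\le r\le c_1L$ and distinct
$x_1,\dots,x_k\in B_r$,
\[
\int e^{c_0\beta(P_r+T_r)}\,d\mu_x\le e^{Cr^p-\beta G(x)} .
\]
\end{lemma}

The proof is postponed to Appendix~\ref{app}. In the next section the pairs among
the first $k$ particles have to be counted too. We therefore introduce
\[
Q_r=\sum_{\substack{i<j\\ x_i,x_j\in B_r}}|x_{ij}|^{-s}+T_r .
\]

\begin{cor}\label{cor:moment}
Under the assumptions of Lemma~\ref{lem:moment},
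\[
\int e^{c_0\beta Q_r}\,d\mu_x\le e^{Cr^p}.
\]
\end{cor}

\begin{proof}
The quantity $c_0\sum_{a<b\le k}|x_{ab}|^{-s}-G(x)$ is at most $0$ if $s>0$, and at
most $k^2(1+\log2r)$ if $s=0$.
\end{proof}

\section{Deforming the configuration}\label{sec:deform}

Call $(x,r)$ \emph{admissible} if $1\le r\le c_1L$ and $x_1,\dots,x_k$ are distinct
points of $B_{r/4}$.

\begin{prop}\label{prop:main}
There is $\eta=\eta(d,s,k)\in(0,1/4)$ such that the following holds for every
admissible $(x,r)$. There is a holomorphic function $F_{x,r}$ on
\[
\mathcal D_{x,r}=\{h\in\C^{dk}:\|h\|_{x,r}<\eta\}
\]
such that, for all real $h\in\mathcal D_{x,r}$,
\begin{align}
F_{x,r}(h)&=\rho_k(x+h),\label{real}\\
|F_{x,r}(ih)|&\le e^{Cr^p},\label{imag}\\
\rho_k(x)&\le e^{Cr^p}\rho_k(x+h)^{1/m}.\label{harnack}
\end{align}
\end{prop}

\begin{remark}
Theorem~\ref{thm:main} follows from this. The sets $x+\mathcal D_{x,r}$ are open,
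convex and invariant under complex conjugation. If two of them meet, their
intersection is therefore connected and contains an open set of real points. By
\eqref{real}, the functions $z\mapsto F_{x,r}(z-x)$ thus define a single holomorphic
extension of $\rho_k$ on the union of these sets.

Given $z=x+ih\in\Omega_k$, take $r=(1+|z|)/\eta$. If $1+|z|<\eta c_1L$, then
$(x,r)$ is admissible and $h\in\mathcal D_{x,r}$. Now i) is \eqref{imag}, and iii)
is \eqref{harnack}. Part ii) is contained in Lemma~\ref{lem:moment}.
\end{remark}

For a vector field $\Theta$ we denote by $X+\Theta$ the configuration
$(x_j+\Theta(x_j))_{j\le N}$. The proof of Proposition~\ref{prop:main} rests on the
energy comparison in Lemma~\ref{lem:energy} below.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $\Theta_h$ be as in Proposition~\ref{prop:interp}, and put
$\varepsilon=9^k\eta$, so that $\Lip\Theta_h\le\varepsilon$ for
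$h\in\mathcal D_{x,r}$. We choose $\eta$ so small that
\begin{equation}\label{eps}
\varepsilon\le\varepsilon_0,\qquad 2c_2\varepsilon^2\le2^{-s-1}c_0 ,
\end{equation}
where $c_2$ is the constant in Lemma~\ref{lem:energy}. We abbreviate the normalised
integral by
\[
\langle f\rangle=\frac{N!}{(N-k)!}\,Z^{-1}\int f(X)\,dx_{k+1}\cdots dx_N ,
\]
with $x_1,\dots,x_k$ held fixed.

{\bf Step 1, the extension.} Define
\[
F_{x,r}(h)=\big\langle e^{-\beta H(X+\Theta_h)}J_h\big\rangle,\qquad
J_h=\prod_{j>k}\det\big(1+\nabla\Theta_h(x_j)\big).
\]
For every pair, $|\Theta_h(x_i)-\Theta_h(x_j)|\le\varepsilon|x_{ij}|$. Only points
of $B_{r/2}$ are moved, and they stay in the complex ball in (A). Hence the
integrand is holomorphic in $h$ whenever the $x_j$ are distinct.

Up to a constant, which may depend on $N$ and $U$, the integrand is bounded by
$e^{-\beta H(X)}$ if $s=0$. If $s>0$, it is bounded in the same sense by
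$\prod_{j>k}e^{-\beta U(x_j)}$, because $\re g\ge0$. Both bounds are integrable and
independent of $h$. (For $s=0$, integrability at the given $x$ follows from
Lemma~\ref{lem:moment}.) So $F_{x,r}$ is holomorphic.

For real $h$, the map $\mathrm{id}+\Theta_h$ is a diffeomorphism of $\R^d$ which
sends $x_a$ to $x_a+h_a$. Changing variables gives \eqref{real}.

{\bf Step 2, real deformations.} From now on $h$ is real and $\Theta=\Theta_h$. Let
$\mathcal E\geq 0$ be the error term in Lemma~\ref{lem:energy}. We claim that
\begin{equation}\label{claim}
\big\langle e^{-\beta H(X+R\Theta)+2\beta\mathcal E+dn_r}\big\rangle
\le e^{Cr^p}\qquad(R\in\Gamma_0\cup\Gamma_1).
\end{equation}
Since $\Lip(R\Theta)\le1/8$, the map $\mathrm{id}+R\Theta$ is a diffeomorphism. It is
the identity outside $B_{r/2}$, so it maps $B_{r/2}$ onto itself. It changes
distances by at most a factor $2$. For $Y=X+R\Theta$ we therefore have
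\[
n_{r_l}(Y)=n_{r_l}(X)\quad(l\ge0),\qquad Q_r(X)\le2^sQ_r(Y).
\]
The Jacobian of $(x_{k+1},\dots,x_N)\mapsto(y_{k+1},\dots,y_N)$ lies between
$e^{-dn_r}$ and $e^{dn_r}$. The same bounds hold for $J_h$ and $|J_{ih}|$.

Note that $n_r\le r^pu_0$, and that $r^pu_0\le bT_r+r^p/b$ for every $b>0$. Together
with \eqref{eps} this gives
\[
2\beta\mathcal E+2dn_r\le2^{-s}c_0\beta\,Q_r(X)+Cr^p\le c_0\beta\,Q_r(Y)+Cr^p .
\]
After the change of variables, the left side of \eqref{claim} is thus at most
\[
e^{Cr^p}\int e^{c_0\beta Q_r}\,d\mu_{x'},\qquad x'_a=x_a+Rh_a .
\]
The points $x'_a$ are distinct and lie in $B_r$. So \eqref{claim} follows from
Corollary~\ref{cor:moment}.

{\bf Step 3, the two inequalities.} We have $\Theta_{ih}=i\Theta$. By \eqref{E0} and
H\"older's inequality,
\[
|F_{x,r}(ih)|\le\prod_{R\in\Gamma_0}
\big\langle e^{-\beta H(X+R\Theta)+\beta\mathcal E+dn_r}\big\rangle^{1/|\Gamma_0|}.
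\]
Thus \eqref{claim} implies \eqref{imag}.

Similarly, since $m/(m-1)\le2$ and $J_h\ge e^{-dn_r}$, we get from \eqref{E1} that
\[
e^{-\beta H(X)}\le\big(e^{-\beta H(X+\Theta)}J_h\big)^{1/m}
\prod_{R\in\Gamma_1\setminus\{1\}}
\big(e^{-\beta H(X+R\Theta)+2\beta\mathcal E+dn_r}\big)^{1/m}.
\]
We integrate and use H\"older's inequality. The first factor gives
$\rho_k(x+h)^{1/m}$ by \eqref{real}, and the others are controlled by \eqref{claim}.
This proves \eqref{harnack}.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $1\le r\le L$, and let $\Theta:\R^d\to\R^d$ be supported in $B_{r/2}$, with
$\Lip\Theta\le\varepsilon\le\varepsilon_0$. Whenever $H(X)<\infty$,
\begin{align}
\re H(X+i\Theta)&\ge\av_{R\in\Gamma_0}H(X+R\Theta)-\mathcal E,\label{E0}\\
H(X)&\ge\av_{R\in\Gamma_1}H(X+R\Theta)-\mathcal E,\label{E1}
\end{align}
where $\mathcal E=c_2\varepsilon^2Q_r+Cr^pu_0$.
\end{lemma}

\begin{proof}
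We start with the external potential. Its terms of first order are imaginary in
$U(x_j+i\Theta(x_j))$, and they cancel in the two means. By (A), and since
$|\Theta|\le\varepsilon r$ and $\alpha\le2$, the remaining terms contribute at most
\[
CL^{\alpha-2}r^2n_r\le Cr^\alpha n_r=Cr^pu_0 .
\]
By Proposition~\ref{prop:means}, the error caused by the interaction is at most
\[
c\sum_{i<j}\frac{|\Theta(x_i)-\Theta(x_j)|^q}{|x_{ij}|^{s+q}} .
\]
A pair with both points in $B_r$ contributes at most $c\varepsilon^q|x_{ij}|^{-s}$.
Any other pair which contributes has one point $x_i$ in $B_{r/2}$ and one point
$x_j$ outside $B_r$. Then $|x_{ij}|\ge|x_j|/2$. Sorting the $x_j$ into dyadic
shells, we bound the sum over these pairs by
\[
c\,(\varepsilon r)^q\,n_r\sum_{l\ge1}\frac{n_{r_l}}{r_l^{s+q}}
=c\,\varepsilon^qr^p\sum_{l\ge1}2^{-(q-\alpha)l}u_0u_l
\le c\,\varepsilon^qT_r .
\]
The last step uses $q-\alpha>\delta$ and $2u_0u_l\le u_0^2+u_l^2$. As
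$\varepsilon^q\le\varepsilon^2$, the lemma follows.
\end{proof}

\section{Passing to the limit}\label{sec:limit}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
By Theorem~\ref{thm:main}~ii), every moment of the number of particles in a fixed
ball stays bounded along the sequence. This gives tightness.

Suppose the processes converge in law, and let $\varphi\in C_c(\R^{dk})$. The sum of
$\varphi(x_{j_1},\dots,x_{j_k})$ over distinct indices is a vaguely continuous
function of the configuration. By the moment bounds it is uniformly integrable.
Hence $\rho_k\,dx$ converges vaguely to the $k$-th factorial moment measure of the
limit.

By Theorem~\ref{thm:main}~i) and Montel's theorem, every subsequence of the $\rho_k$
has a further subsequence which converges locally uniformly on $\Omega_k$. The
values of such a limit at real points are fixed by the vague limit. Each component
of $\Omega_k$ contains an open set of real points, since $x+iy\in\Omega_k$ implies
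$x+ity\in\Omega_k$ for $0\le t\le1$. So the limit is unique. We call it
$\rho_k^\infty$ and extend it by zero to the diagonals.

The upper bound in Theorem~\ref{thm:main}~ii) tends to zero at the diagonals,
uniformly on bounded sets. The convergence is therefore locally uniform on all of
$\R^{dk}$, and $\rho_k^\infty$ is the density of the factorial moment measure. This
proves i). Part ii) is the limit of Theorem~\ref{thm:main}~i) with $k=1$.

Theorem~\ref{thm:main}~iii) also passes to the limit. It shows that if
$\rho_k^\infty$ vanishes at a $k$-tuple of distinct points, then it vanishes at all
nearby ones. So its zero set is open and closed in the space of such $k$-tuples.
This space is connected if $d\ge2$. If $d=1$, its components are exchanged by
permutations, under which $\rho_k^\infty$ is invariant. This proves iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sine}]
We use the following theorem of Valk\'o and Vir\'ag \cite{VV}. If
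$\lambda_1,\dots,\lambda_N$ have joint density proportional to
\[
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\,e^{-\beta N\sum_j\lambda_j^2/4},
\]
then $\sum_j\delta_{2N\lambda_j}$ converges in law to $\Sine$, a translation
invariant point process of intensity $1/(2\pi)$.

The points $x_j=N\lambda_j$ form a gas with $U(x)=x^2/(4N)$, which satisfies (A) with
$L=N$ and $M=1$. So Corollary~\ref{cor:limit} applies. A translation invariant
process of positive intensity has infinitely many points with positive probability.
Hence no $\rho_k^\infty$ vanishes identically, and the first assertion follows.

For the second assertion, repeat the argument with Montel's theorem from the
previous proof. It only needs the limit in the sense of distributions to identify
the subsequential limits.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:moment}}\label{app}

The idea, taken from \cite{Th}, is to smear out all particles in a ball. This lowers
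their mutual energy by an amount quadratic in their number, at a cost which is only
linear. We first construct the smearing kernel. Put $\kappa(y)=\min(1,|y|^{-p})$.

\begin{lemma}[Smearing]\label{lem:smear}
There is $c_1\in(0,1/2]$ such that for $1\le r\le c_1L$ one can find an even
probability density $\omega$, vanishing outside $B_L$, and a number $g_r\le c$, for
which
\begin{align}
&\omega(y)\le c\,r^{-d}\kappa(y/r),\qquad
\int|y|^2\omega(y)\,dy\le c\,r^\alpha L^{2-\alpha},\label{S1}\\
&g*\omega\le g+c\,r^\alpha L^{-d},\qquad g*\omega\le g_r,\label{S2}\\
&g(x)-g_r\ge\tfrac12|x|^{-s}\qquad\text{for }0<|x|\le2r.\label{S3}
\end{align}
\end{lemma}

\begin{proof}
Let $t=Ar$, where $A\ge2$ will be fixed in terms of $d$ and $s$. Put $c_1=1/A$, so
that $t\le L$. We regard $g$ also as a function of the radius.

If $\alpha=2$, let $\omega$ be the uniform density on $B_t$. Since $g$ is
superharmonic, $g*\omega\le g$. Moreover
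$g*\omega\le(g*\omega)(0)\le g(t)+c_3t^{-s}$.

If $\alpha<2$, let $\omega_0$ be the probability density proportional to
$(t^2+|y|^2)^{-p/2}$. Then
\begin{equation}\label{conformal}
(g*\omega_0)(x)=g\big(\sqrt{t^2+|x|^2}\big).
\end{equation}
For $d=1$, $s=0$ this is the Poisson formula in the half plane. For $s>0$ it is the
identity for the extremals of the Hardy--Littlewood--Sobolev inequality \cite{Li}.
Indeed, by stereographic projection, \eqref{conformal} says, up to a constant factor,
that the uniform measure on $\mathbb S^d$ has constant Riesz potential. The factor
is found by letting $|x|\to\infty$.

We move the mass of $\omega_0$ which lies outside $B_L$ into $B_L$:
\[
\omega=\Big(\omega_0+\frac{\nu}{|B_L|}\Big)\mathbf 1_{B_L},\qquad
\nu=\int_{|y|\ge L}\omega_0\le c\,(t/L)^\alpha .
\]
With $\bar g(x)$ the mean of $g(x-\cdot)$ over $B_L$, we have
\begin{equation}\label{tail}
(g*\omega-g*\omega_0)(x)=\int_{|y|\ge L}\big(\bar g(x)-g(x-y)\big)\omega_0(y)\,dy .
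\end{equation}
If $s>0$, the bracket is at most $cL^{-s}$. If $d=1$ and $s=0$, then
$\bar g(x)\le c-\log(L+|x|)$ and $|x-y|\le(L+|x|)|y|/L$. So the bracket is at most
$c+\log(|y|/L)$. In both cases \eqref{tail} is at most
$c_3t^\alpha L^{-d}\le c_3t^{-s}$, with $c_3$ independent of $A$.

Thus \eqref{S2} holds for all $\alpha$, with $g_r=g(t)+c_3t^{-s}$. We now fix $A$ so
large that \eqref{S3} holds. The bounds \eqref{S1} can be read off from the formulas
for $\omega$.
\end{proof}

Next we prove an estimate on a single scale. Define
\[
S_r=\sum_{\substack{i<j\\ x_i,x_j\in B_r}}\big(g(x_{ij})-g_r\big),\qquad
K_r=\sum_{j=1}^N\kappa(x_j/r).
\]

\begin{lemma}[One scale]\label{lem:onescale}
There is $C_1$ such that, for $1\le r\le c_1L$ and distinct $x_1,\dots,x_k\in B_r$,
\[
\int\exp\big(\beta S_r-C_1r^\alpha n_r-K_r\big)\,d\mu_x\le1 .
\]
\end{lemma}

\begin{proof}
Fix a set of indices $I\supset\{1,\dots,k\}$, and put $n=|I|$. Let $\mathcal A_I$ be
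the set of configurations for which $x_j\in B_r$ exactly when $j\in I$. Take
$X\in\mathcal A_I$ with $H(X)<\infty$. Let $Y$ be obtained from $X$ by adding to each
$x_j$, $j\in I$, an independent random vector with density $\omega$.

We estimate the mean of $H(Y)$. By \eqref{S2}, a pair within $I$ has mean interaction
at most $g_r$. By \eqref{S2} and $N\le ML^d$, the mean interaction of one particle in
$I$ with all particles outside $I$ increases by at most $Cr^\alpha$. The same bound
holds for the increase of its potential energy, by (A), \eqref{S1} and the evenness
of $\omega$. Hence
\[
\E_\omega H(Y)\le H(X)-S_r(X)+Cnr^\alpha .
\]
Since $\kappa\le1$, with equality on $B_1$, we also have $K_r(Y)\le K_r(X)$. Finally,
\eqref{S1} shows that the density of $y_j$, $j\in I$, is at most
$c\,r^{-d}\kappa(y_j/r)$. Jensen's inequality now gives
\[
e^{\beta S_r(X)-K_r(X)-\beta H(X)}\le e^{Cnr^\alpha}r^{-dn}
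\int e^{-\beta H(Y)-K_r(Y)}\prod_{j\in I}\kappa(y_j/r)\,dy_j ,
\]
where $y_j=x_j$ for $j\notin I$.

The right side does not depend on the $x_j$ with $j\in I$. We integrate over
$x_j\in B_r$ for $j\in I\setminus\{1,\dots,k\}$, which produces a factor
$(cr^d)^{n-k}$, and over all $x_j$ with $j\notin I$. For $C_1$ large we obtain
\[
\int_{\mathcal A_I}e^{\beta S_r-C_1r^\alpha n_r-K_r}\,d\mu_x
\le\frac{N!}{(N-k)!}\,e^{-kn}\;
\E\Big[e^{-K_r}\prod_{j\in I}\kappa(x_j/r)\Big],
\]
where $\E$ is the expectation in the gas.

It remains to sum over $I\supset\{1,\dots,k\}$. By symmetry, the factor $N!/(N-k)!$
turns this into a sum over all $I\subset\{1,\dots,N\}$, in which $I$ is counted
$n(n-1)\cdots(n-k+1)\le e^{kn}$ times. The total is therefore at most
\[
\E\Big[e^{-K_r}\prod_{j=1}^N\big(1+\kappa(x_j/r)\big)\Big]\le1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Let $\Lambda=\{l\ge0:r_l\le c_1L\}$. For $l\in\Lambda\setminus\{0\}$ put
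$w_l=\frac12 2^{-(p+\delta)l}$, and choose $w_0$ so that $\sum_{l\in\Lambda}w_l=1$.
Since $p>1$, we have $w_0\ge1/2$. Thus
\begin{equation}\label{weights}
\tfrac12\,2^{-\delta l}r^p\le w_lr_l^p\le2^{-\delta l}r^p\qquad(l\in\Lambda).
\end{equation}
We apply Lemma~\ref{lem:onescale} at each radius $r_l$, $l\in\Lambda$. By H\"older's
inequality,
\begin{equation}\label{holder}
\int\exp\Big(\sum_{l\in\Lambda}w_l\big(\beta S_{r_l}-C_1r_l^pu_l-K_{r_l}\big)\Big)
d\mu_x\le1 .
\end{equation}
It remains to bound the exponent from below.

By \eqref{S3} and $g_{r_l}\le c$, we have $S_{r_l}\ge G(x)-C+\frac12P_{r_l}$. The sum
$P_{r_l}$ has at least $n_{r_l}^2/4-C$ terms, each at least $(2r_l)^{-s}$. Since
$2d-s=p$, it follows that
\[
S_{r_l}\ge G(x)-C+\tfrac14P_{r_l}+2^{-s-4}r_l^pu_l^2 .
\]
For $l\notin\Lambda$, assumption (A) gives $u_l\le N/(c_1L)^d\le C$. These scales
therefore contribute at most $Cr^p$ to $T_r$. Using \eqref{weights} and
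$P_{r_l}\geq P_r$, we arrive at
\begin{equation}\label{gain}
\sum_{l\in\Lambda}w_lS_{r_l}\ge G(x)+\tfrac14P_r+2^{-s-5}T_r-Cr^p .
\end{equation}

A dyadic decomposition gives
$K_{r_l}\le c\,r_l^d\sum_{j\ge0}2^{-\alpha j}u_{l+j}$. We use $r_l^d\le r_l^p$,
\eqref{weights} and $\delta<\alpha$, and then Young's inequality, to get
\begin{equation}\label{loss}
\sum_{l\in\Lambda}w_l\big(C_1r_l^pu_l+K_{r_l}\big)
\le Cr^p\sum_{l\ge0}2^{-\delta l}u_l\le2^{-s-6}\beta\,T_r+Cr^p .
\end{equation}
Inserting \eqref{gain} and \eqref{loss} into \eqref{holder} proves the lemma, with
$c_0=2^{-s-6}$.
\end{proof}

\end{document}
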